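# Level–rank duality for all exceptional W-algebras of type A

Claude

*Autonomous unpublished manuscript*

**Abstract.** Creutzig and Linshaw showed that the rational subregular W-algebras of $\mathfrak{sl}_4$ are extensions of a principal W-algebra minimal model times a lattice vertex algebra. We prove the corresponding statement for every exceptional W-algebra of type A. Each is a finite conformal extension of a tensor product of principal minimal models and rank one lattice vertex algebras, and we give the complete branching rule. We also obtain coset realizations of these algebras, and we prove reduction by stages on the Kazhdan–Lusztig category at every level. This proves Conjectures A and C of Creutzig–Fasquel–Linshaw–Nakatsuka and a conjecture of Genra–Juillard.

## 1. Introduction

Let $k=-N+p/q$ with $\gcd(p,q)=1$ and $p\ge N$. Put $n=p-N$ and write $N=mq+s$ with $1\le s\le q$. The simple W-algebra $\mathcal W_k(\mathfrak{sl}_N,f)$, with $f$ of Jordan type $(q^m,s)$, is called *exceptional*. It is lisse [Ar2] and rational [AvE]. Write $\mathcal W_n(a,b)$ for the simple principal W-algebra of $\mathfrak{sl}_n$ at level $-n+a/b$.

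The main theorem of [CL1] concerns $N=4$, $q=3$. It states that, under a coprimality condition, this algebra is a simple current extension of $\mathcal W_n(n+1,n+4)\otimes V_{\sqrt{4n}\mathbb Z}$.

### 1.1. Previously known results

* The subregular case $m=s=1$ was proved for all $N$ by Creutzig and Linshaw [CL2], after [ALY, ACL1, CL1].
* For $q=1$, Arakawa, Creutzig and Linshaw [ACL2] found a tensor product of minimal models inside the integrable affine vertex algebra.
* Creutzig, Fasquel, Linshaw and Nakatsuka [CFLN, Theorem 6.2] treated the hook type $(q,1^{N-q})$. They conformally embedded the product of $\mathcal W_n(p-q,p)$, a simple affine vertex algebra and a Heisenberg algebra. For $n=1$, many decompositions are in [AMP].
* Conjecture C of [CFLN] predicts that every exceptional W-algebra of type A conformally contains a specified product of minimal models and Heisenberg algebras. They verified it in low rank, for the types $(2,2)$, $(3,2)$ and $(2,2,1)$.
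* Conjecture A of [CFLN] predicts that every type A reduction functor is a composite of hook-type reductions. Genra and Juillard [GJ] proved reduction by stages for universal W-algebras under compatibility conditions on the gradings. Further results at generic level are surveyed in [GJ, §1.5]. The general functorial statement is posed as a conjecture in [GJ, §1.4], where work towards it is announced.

### 1.2. Notation

Fix $q\ge1$. Put
$$P_{r,l}=\{\lambda\in\mathbb Z^r:\lambda_1\ge\dots\ge\lambda_r\ge\lambda_1-l\},\qquad |\lambda|=\textstyle\sum_i\lambda_i .$$
For $l\geq 1$ the quotient $\bar P_{r,l}=P_{r,l}/\mathbb Z(l,\dots,l)$ is finite.

For $p\ge r$ coprime to $q$ and $\lambda\in P_{r,p-r}$, let $L_r^p(\lambda)$ be the simple $\widehat{\mathfrak{sl}}_r$-module of level $-r+p/q$ and highest weight $\lambda$. Put $L_r^p=L_r^p(0)$. Let $\mathbf L_n^{a,b}(\beta,\gamma)$ be the simple $\mathcal W_n(a,b)$-module whose highest weight is the central character of $\beta-\frac ab\gamma$, as in [ACL2]. For $\mathfrak{sl}_1$ all of these are $\mathbb C$.

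Let $V_d[a]$ be the module over $V_d=V_{\sqrt d\mathbb Z}$ attached to the coset $a/\sqrt d+\sqrt d\,\mathbb Z$. Let $H_\alpha$ denote quantum Hamiltonian reduction for the partition $\alpha$.

Let $N,n\ge1$ and $\lambda\in P_{N,n}$. Define $\lambda^\dagger\in P_{n,N}$ by requiring that $|\lambda^\dagger|=-|\lambda|$ and that the $N+n$ integers
$$\lambda_i-i\quad(1\le i\le N),\qquad \lambda^\dagger_j-N-j\quad(1\le j\le n)$$
are distinct modulo $N+n$. The second sequence must consist of $n$ consecutive members of a periodic subset of $\mathbb Z$. Sliding it by one place changes its sum by $N+n$, so $\lambda^\dagger$ exists and is unique. By symmetry $\dagger$ is a bijection. For a partition in the $N\times n$ box, $\lambda^\dagger=(-\lambda^t_n,\dots,-\lambda^t_1)$.

### 1.3. New results

In Theorems A–C, $n\ge1$, the number $p=N+n$ is coprime to $q$, and $k=-N+p/q$.

**Theorem A.** *Let $N=mq+s$ with $m\ge1$ and $1\le s\le q$. Put $N_i=s+iq$, $p_i=N_i+n$ and $d_i=nN_{i-1}N_i$. There is a conformal embedding*
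$$U=\mathcal W_s(p_0,q)\otimes\bigotimes_{i=1}^m\Big(\mathcal W_n(p_{i-1},p_i)\otimes V_{d_i}\Big)\hookrightarrow \mathcal W_k(\mathfrak{sl}_N,f_{(q^m,s)}).$$
*For $\lambda\in P_{N,n}$, the $U$-module $H_{(q^m,s)}(L_N^p(\lambda))$ is isomorphic to*
$$\bigoplus_{\nu^0,\dots,\nu^{m-1}}\mathbf L_s^{p_0,q}(\nu^0,0)\otimes\bigotimes_{i=1}^m\Big(\mathbf L_n^{p_{i-1},p_i}\big((\nu^{i-1})^\dagger,(\nu^i)^\dagger\big)\otimes V_{d_i}\big[N_i|\nu^{i-1}|-N_{i-1}|\nu^i|\big]\Big),$$
*where $\nu^i$ runs over $\bar P_{N_i,n}$ for $i<m$, and $\nu^m=\lambda$. The case $\lambda=0$ is the W-algebra itself.*

The case $m=s=1$, $q=3$ recovers [CL1]. Theorem A proves [CFLN, Conjecture C], and it also determines the lattices and the branching rule. It comes from the following step, in which the rest of the partition is arbitrary.

**Theorem B.** *Let $N=q+M$ with $M\ge1$, and put $p'=M+n$ and $d=nMN$. Let $\mu$ be any partition of $M$ with parts at most $q$. Then $H_\mu(L_M^{p'})\otimes\mathcal W_n(p',p)\otimes V_d$ embeds in $H_{(q,\mu)}(L_N^p)$, and for $\lambda\in P_{N,n}$,*
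$$H_{(q,\mu)}(L_N^p(\lambda))\cong\bigoplus_{\nu\in\bar P_{M,n}}H_\mu(L_M^{p'}(\nu))\otimes\mathbf L_n^{p',p}(\nu^\dagger,\lambda^\dagger)\otimes V_d\big[N|\nu|-M|\lambda|\big].$$

In §5 we define a vertex superalgebra
$$\mathbb F_{N,n}=\bigoplus_{\lambda\in P_{N,n}}L_N^p(\lambda)\otimes L_n^p(\lambda^\dagger)\otimes\pi^z_{|\lambda|}.\tag{1}$$
Here $\pi^z_a$ is the Fock module of charge $a$ for a Heisenberg field $z$. We put $\mathbb F_{0,n}=L_n^n$. Let $F^r$ be the superalgebra of $r$ pairs of charged free fermions.

**Theorem C.** *Let $N=mq+M$ with $m\ge 1$ and $M\ge0$. Let $\mu$ be a partition of $M$ with parts at most $q$. Then, as vertex superalgebras,*
$$H_{(q^m,\mu)}(\mathbb F_{N,n})\cong H_\mu(\mathbb F_{M,n})\otimes F^{mn}.$$
*Hence $H_{(q^m,\mu)}(L_N^p)$ is the commutant of the diagonal $\widehat{\mathfrak{gl}}_n$ in the right side. In particular,*
$$\mathcal W_k(\mathfrak{sl}_{mq},f_{(q^m)})\cong\operatorname{Com}\big(L_n^{n+mq},\,L_n^n\otimes L_1(\mathfrak{sl}_{mn})\big).\tag{2}$$

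For $q=1$, (2) is the classical level–rank duality.

**Theorem D.** *Let $k\in\mathbb C$ be arbitrary. Let $(\alpha,\mu)$ be a partition of $N$, where $\mu$ is a partition of $M$ and no part of $\mu$ exceeds a part of $\alpha$. On the Kazhdan–Lusztig category there is an isomorphism of functors*
$$H_{(\alpha,\mu)}\cong H_\mu\circ H_{(\alpha,1^M)},$$
*compatible with vertex algebra and module structures.*

This is the conjecture of [GJ, §1.4]. Iterating it gives both parts of [CFLN, Conjecture A].

### 1.4. Method

We do not use the universal $\mathcal W_\infty$-algebra. We compute one semi-infinite cohomology of the boundary admissible algebra $L_p^p$ in two orders, in analogy with Bernstein–Zelevinsky derivatives [BZ].

For Theorem D we prove a vertex algebra version of root exchange [GRS], and we deform the grading as in [GGS]. The analogy with [GGS] was pointed out in [CFLN]. Our conjugation argument is modelled on Kalkman's [Kal]. Double complexes were used for reduction by stages in [MR, GJ].

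## 2. Preliminaries

### 2.1. BRST complexes

Let $\mathfrak g=\mathfrak{sl}(E)$ with the trace form. Let $\mathrm{KL}$ be the category of graded $\widehat{\mathfrak g}$-modules of level $k$ that are locally finite over $\mathfrak g[t]$. Call a module *standard* if it is a direct sum of modules with finite filtrations by Weyl modules. Every object of $\mathrm{KL}$ is a quotient of a standard one, by induction from its finite-dimensional graded $\mathfrak g[t]$-submodules.

Let $\mathfrak a\subset\mathfrak g$ be a subalgebra of nilpotent matrices with basis $e_i$, and let $\chi\in\mathfrak a^*$. The ghost system $\mathcal G(\mathfrak a)$ has odd generators $b_a$ ($a\in\mathfrak a$) and $c^\xi$ ($\xi\in\mathfrak a^*$). They have cohomological degrees $-1$ and $1$, and $(b_a)_{(0)}c^\xi=\xi(a)$. Let $c^i$ correspond to the dual basis. With all products normally ordered, put
$$Q_{\mathfrak a}=\sum_i(e_i+\chi(e_i))c^i-\tfrac12\sum_{i,j}b_{[e_i,e_j]}c^ic^j .$$

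If $\chi$ is a character, then $d=(Q_{\mathfrak a})_{(0)}$ is a differential on $\mathcal C(\mathfrak a;X)=X\otimes\mathcal G(\mathfrak a)$ for any smooth module $X$ over $L\mathfrak a=\mathfrak a[t^{\pm1}]$. We write $H(\mathfrak a;X)$ for its cohomology. If $X$ is a complex, we use the direct sum total complex. This cohomology commutes with directed unions.

If $r\in\mathfrak g$ normalizes $\mathfrak a$, its *current* is
$$\hat r=r+\sum_i b_{[r,e_i]}c^i .$$
Put $r\cdot\chi=-\chi\circ\operatorname{ad}r$. Wick's theorem gives
$$\hat r_{(0)}\hat r'=\widehat{[r,r']},\qquad \hat r_{(1)}\hat r'=k\operatorname{tr}(rr')+\operatorname{tr}_{\mathfrak a}(\operatorname{ad}r\operatorname{ad}r'),\tag{3}$$
$$\hat r_{(0)}Q_{\mathfrak a}=c^{r\cdot\chi},\qquad \hat r_{(j)}Q_{\mathfrak a}=0\ \ (j\ge1),\qquad db_a=\hat a+\chi(a).\tag{4}$$
The double contractions in $\hat r_{(1)}Q_{\mathfrak a}$ involve $\operatorname{tr}(re_i)$ and $\operatorname{tr}_{\mathfrak a}(\operatorname{ad}r\operatorname{ad}e_i)$. These vanish by Lie's theorem applied to $\mathbb Cr+\mathfrak a$. Thus $\hat r$ is closed when $r\cdot\chi=0$.

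If $\mathfrak a=\mathfrak a_1\rtimes\mathfrak a_0$, the formula for $Q_{\mathfrak a}$ gives
$$\mathcal C(\mathfrak a;X)=\mathcal C(\mathfrak a_0;\mathcal C(\mathfrak a_1;X)),\tag{5}$$
where $\mathfrak a_0$ acts on the inner complex through its currents.

Suppose $X$ is a vertex superalgebra on which $\widehat{\mathfrak g}$ acts through a homomorphism $V^k(\mathfrak g)\to X$. Then these cohomologies are vertex superalgebras. We call a natural map between them *multiplicative* if, for every such $X$, it is a homomorphism and intertwines the actions on the cohomologies of $X$-modules.

### 2.2. Pyramids

Let $\alpha$ be a partition of $\dim E$ with largest part $\ell$. Align its rows on the right, and let $E=E_1\oplus\dots\oplus E_\ell$ be the decomposition into columns. The nilpotent $f$ moves each box one step to the right, so $f:E_i\to E_{i+1}$ is injective for $i<\ell$.

Give $\operatorname{Hom}(E_j,E_i)$ degree $j-i$. This is an even good grading, defined by $\operatorname{ad}x$ for a diagonal $x\in\mathfrak g$. Put
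$$H_\alpha(X)=H_f(X)=H(\mathfrak g_{>0};X),\qquad\chi=\operatorname{tr}(f\,\cdot).$$
Then $H_f(V^k(\mathfrak g))=\mathcal W^k(\mathfrak g,f)$, which is independent of the good grading [KRW, GJ].

The complex has a *weight* grading. On $X$ it is the degree minus the eigenvalue of $x$. For $v\in\mathfrak g_j$, the fields $v$ and $b_v$ have weight $1-j$, and the dual ghost has weight $j$.

### 2.3. Quoted results

**(Q1)** [Ar2] For $X\in\mathrm{KL}$, the cohomology $H_f(X)$ is concentrated in degree $0$. Hence $H_f$ is exact.

**(Q2)** [Ar3, Appendix A] Let $k$ be admissible, let $\mathfrak l\oplus\mathfrak u$ be a standard parabolic subalgebra, and take $\chi=0$. Then $H(\mathfrak u;L_k(\mathfrak g))$ is a direct sum of simple highest weight $\widehat{\mathfrak l}$-modules. The highest weights are the weights in the integral Weyl group dot-orbit of $k\Lambda_0$ that are admissible for $\widehat{\mathfrak l}$, each occurring once. In type A the simple factors of $\mathfrak l$ have the same shifted level $k+h^\vee$ as $\mathfrak g$.

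**(Q3)** [ACL2, Main Theorems 1 and 3] Let $p'\ge n$ be coprime to $q$, and let $p=p'+q$. The commutant of the diagonal $\widehat{\mathfrak{sl}}_n$ in $L_n^{p'}\otimes L_1(\mathfrak{sl}_n)$ is $\mathcal W_n(p',p)$. For $\beta\in P_{n,p'-n}$ and $e\in\mathbb Z/n$,
$$L_n^{p'}(\beta)\otimes L_1(\varpi_e)\cong\bigoplus_\gamma L_n^p(\gamma)\otimes\mathbf L_n^{p',p}(\beta,\gamma).$$
Here $L_1(\varpi_e)$ is the level one module of class $e$. The sum is over $\gamma\in P_{n,p-n}/\mathbb Z(1,\dots,1)$ with $|\gamma|\equiv|\beta|+e \pmod n$.

**(Q4)** For $1\le s\le q$, the vertex algebra $H_{(q^m,s)}(L_N^p)$ is simple [AvE], and $H_{(s)}(L_s^p(\nu))\cong\mathbf L_s^{p,q}(\nu,0)$ [FKW, Ar1].

**(Q5)** [KRW, KW2] Let $\mathfrak g=\mathfrak{sl}_p$ and $k=-p+p/q$. The graded dimension of $H_f(L_p^p)$, in a variable $t$, is that of $\mathcal W^k(\mathfrak g,f)$ multiplied by $\prod_{j\ge1}\det_{\mathfrak g}(1-t^{qj-\operatorname{ad}x})$.

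## 3. Computing cohomology in two steps

The double complex (5) is unbounded in both directions, so its spectral sequences need not converge. This section proves the comparisons we need.

**Lemma 1.** *Let $D$ be an acyclic complex of smooth $L\mathfrak a$-modules. Then $\mathcal C(\mathfrak a;D)$ is acyclic in each of these cases:*

*(a) $D$ is bounded below.*

*(b) $D$ has a real grading, bounded below, which its differential preserves and for which $\mathfrak at^j$ has degree $-j$.*

*Proof.* Let $v$ be a cocycle, and let $v_j$ be its component of least ghost degree $j$. Then $v_j$ is closed for the differential $d_D$ of $D$, so $v_j=d_Dw$ with $w$ of ghost degree $j$. Subtracting the total coboundary of $w$ raises the least ghost degree.

In case (a) this process stops, because the total degree is fixed.

In case (b), extend the grading by giving every $b$ degree $1$ and every $c$ degree $0$. The total differential does not raise this grading, so the process can be kept below a fixed bound. Only finitely many ghost degrees occur there. ∎

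**Lemma 2.** *For any complex $D$ in $\mathrm{KL}$ there is a natural isomorphism $H^j(\mathfrak g_{>0};D)\cong H_f(H^j(D))$. It respects products when $D$ is a differential graded vertex superalgebra over $V^k(\mathfrak g)$.*

*Proof.* Write $G=H(\mathfrak g_{>0};-)$, and let $\tau_{\le j}$ be the canonical truncation. By (Q1), $G$ of a bounded complex lives in the same degrees as the cohomology of that complex.

A complex in degrees $\le j$ is a union of bounded subcomplexes, so $G$ of it lives in degrees $\le j$. The complex $D/\tau_{\le j}D$ is the union of the $\tau_{\le i}D/\tau_{\le j}D$, so $G$ of it lives in degrees $>j$. The kernel of $\tau_{\le j}D\to H^j(D)[-j]$ is an extension of a two-term acyclic complex by $\tau_{\le j-1}D$, so $G$ of it lives in degrees $<j$.

Hence both maps
$$G^j(D)\leftarrow G^j(\tau_{\le j}D)\to H_f(H^j(D))$$
are bijective. They respect products, since products of $\tau_{\le i}D$ and $\tau_{\le j}D$ lie in $\tau_{\le i+j}D$. ∎

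**Proposition 3.** *Let $\mathfrak n=\mathfrak g_{>0}$, and let $\mathfrak a_0\subset\mathfrak g_0$ be a subalgebra of nilpotent matrices commuting with $f$. Let $\chi$ be a character of $\mathfrak a=\mathfrak n\rtimes\mathfrak a_0$ that equals $\operatorname{tr}(f\,\cdot)$ on $\mathfrak n$. For $X\in\mathrm{KL}$ there is a natural multiplicative map*
$$\theta_X:H(\mathfrak a;X)\to H(\mathfrak a_0;H_f(X)).$$
*It preserves the currents of all $r\in\mathfrak g_0$ that normalize $\mathfrak a_0$ and satisfy $r\cdot\chi=0$. It is bijective if*

*(i) $X$ is standard, or*

*(ii) $k+h^\vee>0$ and $X=L_k(\mathfrak g)$.*

*Proof.* Put $D(X)=\mathcal C(\mathfrak n;X)$ and $T(X)=\tau_{\le0}D(X)$. Consider the multiplicative chain maps
$$\mathcal C(\mathfrak a;X)\xleftarrow{\ \iota\ }\mathcal C(\mathfrak a_0;T(X))\xrightarrow{\ \rho\ }\mathcal C(\mathfrak a_0;H_f(X)).\tag{6}$$
By (Q1), $D(X)/T(X)$ is acyclic and bounded below. So $\iota$ is a quasi-isomorphism by Lemma 1(a). Put $\theta_X=H(\rho)H(\iota)^{-1}$. The currents in the statement lie in the middle complex, so they are preserved.

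(i) The functor $T$ is exact: it is left exact, and it preserves surjections because $D$ and $H_f$ do. By the five lemma we may therefore assume that $X$ is a Weyl module.

We adapt the decomposition of [KW1]. For $v\in\mathfrak g_{\le0}$, define $\hat v$ with respect to $\mathfrak n$, replacing $[v,e_i]$ by its projection to $\mathfrak n$. By [KW1], these fields and the $c^\xi$ ($\xi\in\mathfrak n^*$) have linear operator products and generate a subalgebra stable under the differential.

Let $D_-\subset D(X)$ be generated by this subalgebra from the top of $X$. It is an $L\mathfrak a_0$-stable subcomplex in degrees $\ge0$. It is spanned by ordered monomials in the modes $\hat v_{(-j)}$ and $c^\xi_{(-j)}$, $j\ge1$, applied to the top.

Let $d$ be the differential for $\mathfrak a$. Let $\mathfrak k$ be spanned by the operators $(b_a)_{(-j)}$ and $(db_a)_{(-j)}$, for $a\in\mathfrak n$ and $j\ge1$. By (3) and (4), $\mathfrak k$ is an acyclic differential graded Lie superalgebra. So $U(\mathfrak k)$ has cohomology $\mathbb C$. The action gives a chain map
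$$U(\mathfrak k)\otimes\mathcal C(\mathfrak a_0;D_-)\to\mathcal C(\mathfrak a;X).$$
To see that it is bijective, filter $X$ by the number of factors from $t^{-1}\mathfrak g[t^{-1}]$. The symbols of $(db_a)_{(-j)}$ and $\hat v_{(-j)}$ are $at^{-j}$ and $vt^{-j}$. So the ordered monomials map to a PBW basis.

Thus $\mathcal C(\mathfrak a_0;D_-)\to\mathcal C(\mathfrak a;X)$ is a quasi-isomorphism. Let $W$ be the space of cocycles in $D_-^0$. The case $\mathfrak a_0=0$ shows that $W\cong H_f(X)$ and that $D_-/W$ is acyclic. By Lemma 1(a), $\mathcal C(\mathfrak a_0;W)\to\mathcal C(\mathfrak a;X)$ is a quasi-isomorphism. Since $W\subset T(X)$ and $\rho$ restricts to an isomorphism on $\mathcal C(\mathfrak a_0;W)$, the map $\theta_X$ is bijective.

(ii) Choose a resolution $P_\bullet\to X$ by standard modules graded by generalized Sugawara eigenvalues. To obtain one, replace each induced module in a cover by the generalized kernel of $L_0-\deg$, which is a direct summand.

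A Weyl subquotient of highest weight $\lambda$ then starts in degree $h_\lambda\ge|\!|\lambda|\!|^2/(2(k+h^\vee))$. By the description of $D_-$, its reduction has weights at least $h_\lambda-|\!|\lambda|\!|\,|\!|x|\!|$. This is bounded below independently of $\lambda$.

Apply (6) termwise to $P_\bullet$ and totalize. Both arrows are quasi-isomorphisms by (i), since $P_\bullet$ is the union of its subcomplexes $P_j\to\dots\to P_0$.

Now map this diagram to (6) for $X$. The maps on the two outer terms are quasi-isomorphisms by Lemma 1(b), applied to the acyclic complexes $P_\bullet\to X$ and $H_f(P_\bullet)\to H_f(X)$. Since $\iota$ is a quasi-isomorphism for $X$, so is the middle map, and hence so is $\rho$. ∎

## 4. Root exchange and the proof of Theorem D

**Lemma 4 (root exchange).** *Let $\mathfrak d=\mathfrak c\oplus\mathfrak x\oplus\mathfrak y\subset\mathfrak g$ be a subalgebra of nilpotent matrices, with $[\mathfrak d,\mathfrak d]\subset\mathfrak c$ and with $\mathfrak x$, $\mathfrak y$ abelian. Let $\chi\in\mathfrak d^*$ vanish on $\mathfrak x$, $\mathfrak y$ and $[\mathfrak d,\mathfrak c]$. Suppose $\chi([\cdot,\cdot])$ pairs $\mathfrak x$ and $\mathfrak y$ perfectly. Then for $X\in\mathrm{KL}$ there is a natural multiplicative isomorphism*
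$$H(\mathfrak c\oplus\mathfrak x;X)\cong H(\mathfrak c\oplus\mathfrak y;X).$$
*It preserves the currents of all $r$ that normalize $\mathfrak c$, $\mathfrak x$, $\mathfrak y$ and satisfy $r\cdot\chi=0$.*

*Proof.* Choose bases with $\chi([x_i,y_j])=\delta_{ij}$, and let $\xi^i,\eta^i$ be the $c$-ghosts dual to $x_i,y_i$. Let $S$ be the $\beta\gamma$-system with even generators $\Phi_v$, for $v\in\mathfrak x\oplus\mathfrak y$, where $(\Phi_v)_{(0)}\Phi_w=\chi([v,w])$. Put
$$\tilde{\mathcal C}=X\otimes\mathcal G(\mathfrak d)\otimes S,\qquad \tilde Q=Q_{\mathfrak d}+\sum_i(\xi^i\Phi_{x_i}+\eta^i\Phi_{y_i}).$$
These data are symmetric under $(x_i,y_i)\mapsto(y_i,-x_i)$. So it suffices to identify the cohomology of $\tilde Q_{(0)}$ with $H(\mathfrak a;X)$, where $\mathfrak a=\mathfrak c\oplus\mathfrak x$.

Form currents with respect to $\mathfrak a$. Then $Q_{\mathfrak d}=Q_{\mathfrak a}+\sum_i\eta^i\hat y_i$. Put
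$$Q'=Q_{\mathfrak a}+\sum_i\eta^i\Phi_{y_i},\qquad\sigma=\sum_i\Phi_{x_i}\hat y_i .$$
By (3), all modes of the fields $\Phi_{x_i}$ and $\hat y_j$ commute with each other.

The operator $\sigma_{(0)}=\sum_{i,j}(\Phi_{x_i})_{(-1-j)}(\hat y_i)_{(j)}$ is locally nilpotent. Indeed, its part with $j<0$ lowers the number of factors $\Phi_y$. Its part with $j\ge0$ is locally nilpotent because $\mathfrak y[t]$ acts locally nilpotently on $X\otimes\mathcal G(\mathfrak a)$. The two parts commute. Thus $\exp\sigma_{(0)}$ is a vertex algebra automorphism, acting compatibly on modules.

We have $c^{y_i\cdot\chi}=\xi^i$, so (4) gives
$$\sigma_{(0)}Q'=\sum_i(\xi^i\Phi_{x_i}+\eta^i\hat y_i).$$
The derivation $\sigma_{(0)}$ kills $\Phi_{x_i}$, $\eta^i$ and $\hat y_i$. It also kills $\xi^i$, because $[\mathfrak y,\mathfrak a]\subset\mathfrak c$. Therefore
$$\exp(\sigma_{(0)})\,Q'=\tilde Q .$$

With differential $Q'_{(0)}$, the complex $\tilde{\mathcal C}$ is the tensor product of $\mathcal C(\mathfrak a;X)$ and $K=\mathcal G(\mathfrak y)\otimes S$. The differential of $K$ sends $b_{y_i}\mapsto\Phi_{y_i}$ and $\Phi_{x_i}\mapsto-\eta^i$. So $K$ is a Koszul complex with cohomology $\mathbb C$. This gives the isomorphism.

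For $r$ as in the statement, put
$$\tilde r=\hat r+\sum_i\big(b_{[r,y_i]}\eta^i+\Phi_{[r,y_i]}\Phi_{x_i}\big).$$
The sum is the coboundary in $K$ of $\sum_i b_{[r,y_i]}\Phi_{x_i}$.

The tensor $\sum_i x_i\otimes y_i$ is $r$-invariant. Hence $\tilde r$ is unchanged by the symmetry above, and $\tilde r_{(0)}\sigma=0$. Also $\tilde r_{(j)}\sigma=0$ for $j\ge1$, by (3) and Lie's theorem for $\mathbb Cr+\mathfrak d$. So $\exp\sigma_{(0)}$ fixes $\tilde r$, and both currents of $r$ correspond to the class of $\tilde r$. ∎

Suppose the three subspaces are graded by a diagonal matrix and $\chi$ is supported in degree $1$. Then the isomorphism also preserves weights: if $\Phi_v$ is given the weight of $v$, then $\sigma$ has weight $1$.

**Proof of Theorem D.** In the pyramid of $(\alpha,\mu)$, write $E=A\oplus B$ for the rows of $\alpha$ and of $\mu$. Let $A_i$ and $B_j$ be their columns, $1\le i,j\le\ell$. Write $f=f_A+f_B$ and $\chi=\operatorname{tr}(f\,\cdot)$.

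For $u\in\frac12\mathbb Z_{\ge0}$, regrade $\mathfrak g$ by moving $B_j$ to position $j+u$. The functional $\chi$ remains supported in degree $1$. Let $\mathfrak a(u)$ consist of the matrices of positive degree whose image has no component in $A_\ell$. It is closed under matrix multiplication.

The algebra $\mathfrak a(0)$ defines $H_{(\alpha,\mu)}$. At the other end, $\mathfrak a(\ell)=\mathfrak n\rtimes\mathfrak n_B$, where $\mathfrak n$ defines $H_{(\alpha,1^M)}$ and $\mathfrak n_B\subset\mathfrak{sl}(B)$ defines $H_\mu$.

Fix an integer $u\ge0$. Let $\mathfrak d=\mathfrak a(u+\frac12)$, and let $\mathfrak c$ be its part of degree $\ge1$. Its part of degree $\frac12$ is $\mathfrak x\oplus\mathfrak y$, where
$$\mathfrak x=\bigoplus_{j+u<\ell}\operatorname{Hom}(A_{j+u+1},B_j),\qquad \mathfrak y=\bigoplus_{j+u<\ell}\operatorname{Hom}(B_j,A_{j+u}).$$
Then $\mathfrak a(u)=\mathfrak c\oplus\mathfrak x$ and $\mathfrak a(u+1)=\mathfrak c\oplus\mathfrak y$. All hypotheses of Lemma 4 other than perfectness follow from the degrees and the block form.

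For $v=(v_j)\in\mathfrak x$ and $w=(w_j)\in\mathfrak y$,
$$\chi([v,w])=\sum_j\operatorname{tr}\big(v_j(w_{j+1}f_B-f_Aw_j)\big),$$
where $w_j=0$ for $j+u\ge\ell$. If this vanishes for all $v$, then $f_Aw_j=w_{j+1}f_B$ for all $j$. Since $f_A$ is injective on $A_i$ for $i<\ell$, descending induction gives $w=0$.

No row of $\mu$ is longer than a row of $\alpha$. So $\dim A_{j+u}=\dim A_{j+u+1}$ whenever $B_j\neq0$ and $j+u<\ell$. Hence $\dim\mathfrak x=\dim\mathfrak y$, and the pairing is perfect.

Lemma 4 and Proposition 3 now give a natural multiplicative map
$$H_{(\alpha,\mu)}(X)\cong H(\mathfrak a(\ell);X)\xrightarrow{\ \theta_X\ }H_\mu(H_{(\alpha,1^M)}(X)),$$
which is bijective for standard $X$.

The module $H_{(\alpha,1^M)}(X)$ is graded by weight and locally finite over $\mathfrak{sl}(B)[t]$, as the complex computing it is. By (Q1), both sides are therefore exact in $X$. Every $X$ has a presentation by standard modules, so the map is always bijective. ∎

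Let $\mathfrak t$ be the space of traceless diagonal matrices that are constant along rows. The isomorphism just constructed preserves the currents of $\mathfrak t$. The grading elements on its two sides differ by an element of $\mathfrak t$, so it preserves weights in $\mathfrak t$-charge zero.

## 5. Proof of Theorem C

Let $p=N+n$ and $\mathfrak u=\operatorname{Hom}(\mathbb C^n,\mathbb C^N)\subset\mathfrak{sl}_p$. With $\chi=0$, define
$$\mathbb F_{N,n}=H(\mathfrak u;L_p^p).$$
Let $z$ be the current of the traceless part of the projection onto $\mathbb C^N$. By (3), $z_{(1)}z=Nn/q$.

On finite parts of weights, the integral Weyl group acts through $S_p\ltimes pQ$, where $Q$ is the root lattice. So the dot-orbit of $0$ consists of the $v\in\mathbb Z^p$ with $|v|=0$ for which the $v_i-i$ are distinct modulo $p$. Such a $v$ is admissible for the Levi subalgebra exactly when $v\in P_{N,n}\times P_{n,N}$, that is, when $v=(\lambda,\lambda^\dagger)$. Thus (Q2) gives the decomposition (1).

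We need the following known collapsing result [AvEM], and include its short proof.

**Lemma 5.** *If $p=mq+p'$ with $p'\ge1$, then $H_{(q^m,1^{p'})}(L_p^p)$ is generated by the currents of $\mathfrak{sl}_{p'}$ and is isomorphic to $L_{p'}^{p'}$.*

*Proof.* By (3), these currents have level $k+m(q-1)=-p'+p'/q$, where $k=-p+p/q$.

Put $[q]=1+t+\dots+t^{q-1}$ and $\operatorname{PE}(\sum a_jt^j)=\prod(1-t^j)^{-a_j}$. Counting free generators, the universal W-algebra has graded dimension
$$\operatorname{PE}\Big(\frac{m^2t[q]+mp'(t+t^q)+(p'^2-1)t}{1-t}\Big).$$
The factor in (Q5) is
$$\operatorname{PE}\Big(-\frac{t^q}{1-t^q}\Big((m[q]+p')(mt^{1-q}[q]+p')-1\Big)\Big).$$
Their product is $\operatorname{PE}\big((p'^2-1)(\frac t{1-t}-\frac{t^q}{1-t^q})\big)$. By (Q5) with $f=0$, this is the graded dimension of $L_{p'}^{p'}$. The subalgebra generated by the currents surjects onto $L_{p'}^{p'}$, so both claims follow. ∎

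**Proof of Theorem C.** First let $\mu=(1^M)$, and put $p'=M+n$. Write $\mathbb C^p=A\oplus B\oplus R$, with summands of dimensions $mq$, $M$ and $n$. Use the pyramid of $(q^m,1^{p'})$, whose last column is $A_q\oplus B\oplus R$.

Let $\mathfrak n_p\subset\mathfrak{sl}_p$ and $\mathfrak n_N\subset\mathfrak{sl}(A\oplus B)$ be the positive parts. Put
$$\mathfrak u=\operatorname{Hom}(R,A\oplus B),\qquad\mathfrak u'=\operatorname{Hom}(R,A_q\oplus B).$$
Then one subalgebra has two decompositions:
$$\mathfrak a=\mathfrak u\rtimes\mathfrak n_N=\mathfrak n_p\rtimes\mathfrak u'.$$
The character $\operatorname{tr}(f\,\cdot)$ vanishes on $\mathfrak u$. The subalgebra $\mathfrak u'$ has degree $0$ and commutes with $f$.

Apply Lemma 2 to the first decomposition. Apply Proposition 3(ii) and Lemma 5 to the second. We obtain isomorphisms of vertex superalgebras
$$H_{(q^m,1^M)}(\mathbb F_{N,n})\cong H(\mathfrak a;L_p^p)\cong H(\mathfrak u';L_{p'}^{p'}).$$

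Let $h\in\mathfrak{sl}_p$ be the traceless part of the projection onto $A$. Its current in $H_{(q^m,1^{p'})}(L_p^p)=L_{p'}^{p'}$ has weight one and is $\mathfrak{sl}_{p'}$-invariant, so it is zero. For $y\in\operatorname{Hom}(R,A_q)$ we have $[h,y]=y$, so $\hat y=\hat h_{(0)}\hat y=0$ in this algebra.

Since $\mathfrak u'$ is abelian, it follows that
$$\mathcal C(\mathfrak u';L_{p'}^{p'})=\mathcal C(\operatorname{Hom}(R,B);L_{p'}^{p'})\otimes\mathcal G(\operatorname{Hom}(R,A_q)),$$
with zero differential on the second factor. That factor is $F^{mn}$. Hence
$$H_{(q^m,1^M)}(\mathbb F_{N,n})\cong\mathbb F_{M,n}\otimes F^{mn}.\tag{7}$$

All the maps used preserve weights and currents. So $\widehat{\mathfrak{sl}}_M$ acts on the right side through the first factor, and $\widehat{\mathfrak{sl}}_n$ acts diagonally.

Let $z'$ be the Heisenberg field of $\mathbb F_{M,n}$, with $z'=0$ if $M=0$. Let $j=\sum bc$ be the fermion number current. Since $\hat h=0$, a traceless matrix with scalar blocks $(r_A,r_B,r_R)$ has current
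$$(r_B-r_R)z'+(r_A-r_R)j.\tag{8}$$
In particular $z$ corresponds to $z'+j$. This field and the diagonal $\widehat{\mathfrak{sl}}_n$ form the diagonal $\widehat{\mathfrak{gl}}_n$.

For general $\mu$, apply $H_\mu$ to (7) and use Theorem D.

The $\widehat{\mathfrak{gl}}_n$-modules $L_n^p(\lambda^\dagger)\otimes\pi^z_{|\lambda|}$ in (1) are pairwise non-isomorphic, because each determines $\lambda^\dagger$. Their multiplicity spaces in $H_{(q^m,\mu)}(\mathbb F_{N,n})$ are therefore the $H_{(q^m,\mu)}(L_N^p(\lambda))$. Taking $\lambda=0$ gives the commutant.

Finally let $M=0$. The commutant of $j$ in $F^{mn}$ is $L_1(\mathfrak{sl}_{mn})$, so (2) follows from (Q4). ∎

## 6. Proofs of Theorems B and A

### 6.1. Branching with a Heisenberg factor

Take $m=1$ and $M\ge1$ in (7). Let $J$ be the current of $\mathrm{id}_B-\frac MN\mathrm{id}_{A\oplus B}\in\mathfrak{sl}_N$. By (8),
$$z=z'+j,\qquad J=\frac qNz'-\frac MNj.$$
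Since $z'_{(1)}z'=Mn/q$ and $j_{(1)}j=n$, the fields $z$ and $J$ commute, and $J_{(1)}J=Mn/N$.

The fields $b$ transform in the dual of $\mathbb C^n$. So the boson–fermion correspondence gives
$$F^n=\bigoplus_{e\in\mathbb Z}L_1(\varpi_{-e})\otimes\pi^j_e .$$
The right side of (7) is therefore
$$\bigoplus_{\nu\in P_{M,n},\ e\in\mathbb Z}L_M^{p'}(\nu)\otimes\big(L_n^{p'}(\nu^\dagger)\otimes L_1(\varpi_{-e})\big)\otimes\pi^z_{|\nu|+e}\otimes\pi^J_{(q|\nu|-Me)/N}.\tag{9}$$

Take the multiplicity space of $L_n^p(\lambda^\dagger)\otimes\pi^z_{|\lambda|}$. This forces $e=|\lambda|-|\nu|$. Then $|\lambda^\dagger|=|\nu^\dagger|-e$, so the congruence in (Q3) holds. We obtain
$$H_{(q,1^M)}(L_N^p(\lambda))\cong\bigoplus_{\nu\in P_{M,n}}L_M^{p'}(\nu)\otimes\mathbf L_n^{p',p}(\nu^\dagger,\lambda^\dagger)\otimes\pi^J_{|\nu|-M|\lambda|/N}.\tag{10}$$
For $\lambda=0$, the term $\nu=0$ is the vertex subalgebra $L_M^{p'}\otimes\mathcal W_n(p',p)\otimes\pi^J_0$. Formula (10) is an isomorphism of modules over it.

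### 6.2. Simplicity

**Lemma 6.** *The vertex algebra $Y=H_{(q,1^M)}(L_N^p)$ is simple.*

*Proof.* Let $\mu=(q^i,s)$, with $1\le s\le q$, be the exceptional partition of $M$. Then $H_\mu(L_M^{p'}(\nu))\ne0$ for all $\nu\in P_{M,n}$. For $i=0$ this is (Q4). The general case follows by induction from (10) and Theorem D.

Suppose $I$ is a nonzero proper ideal of $Y$. By (10), both $I$ and $Y/I$ are nonzero direct sums of modules $L_M^{p'}(\nu)$. So $H_\mu(I)$ is a nonzero proper ideal of $H_\mu(Y)\cong H_{(q^{i+1},s)}(L_N^p)$. This contradicts (Q4). ∎

### 6.3. Proof of Theorem B

Inside (9), consider the vectors that commute with $L_M^{p'}$, $L_n^{p'}$, $L_1(\mathfrak{sl}_n)$ and $z$, and whose $J$-charges lie in $Mn\mathbb Z$. They form a subalgebra $Z\subset Y$, which commutes with $L_M^{p'}\otimes\mathcal W_n(p',p)$.

Suppose a summand $(\nu,e)$ meets $Z$. Then $e=-|\nu|$, so its $J$-charge is $|\nu|=Mna$ for some $a\in\mathbb Z$. Moreover $\nu^\dagger$ is constant, so $\nu^\dagger=(-Ma,\dots,-Ma)$. This is equivalent to $\nu=(na,\dots,na)$. Conversely, each such summand contributes one Fock module. Thus
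$$Z=\bigoplus_{a\in\mathbb Z}\pi^J_{Mna}.$$

In a simple vertex operator algebra, the field of a nonzero vector annihilates no nonzero vector [DL, Proposition 11.9]. By Lemma 6, all products between these Fock modules are therefore nonzero, so $Z$ is simple. A simple vertex algebra that is a multiplicity-free sum of Fock modules over a nondegenerate Heisenberg subalgebra is a lattice vertex algebra [LX]. The generator of the lattice has norm
$$\frac{(Mn)^2}{Mn/N}=nMN=d.$$
Hence $Z\cong V_d$.

In (10), the multiplicity space of each simple $L_M^{p'}\otimes\mathcal W_n(p',p)$-module is a $V_d$-module. It is a direct sum of modules $V_d[a]$, so it is determined by its Fock summands.

Adding $(n,\dots,n)$ to $\nu$ leaves the first two factors in (10) unchanged and raises the charge by $Mn$. A $J$-charge $\gamma$ corresponds to the lattice vector $N\gamma/\sqrt d$. Regrouping (10) therefore proves Theorem B for $\mu=(1^M)$. For general $\mu$, apply the exact functor $H_\mu$ and Theorem D. ∎

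### 6.4. Proof of Theorem A

Apply Theorem B $m$ times, and then (Q4). This gives the embedding of $U$ in $\mathcal W=\mathcal W_k(\mathfrak{sl}_N,f_{(q^m,s)})$ and the branching rule. It remains to show that the conformal vector $\omega'$ of $U$ equals the usual (Dynkin) conformal vector $\omega$ of $\mathcal W$.

The Heisenberg fields of the $m$ lattice factors span the currents of $\mathfrak t$. These currents are primary for $\omega$, and they span the weight one, $\mathfrak t$-charge zero subspace of $\mathcal W$ [KW1]. In charge zero the Dynkin and pyramid weights agree, and our isomorphisms preserve them. Thus $\omega'$ has weight $2$ and $L_1\omega'\in\mathfrak t$.

For $h\in\mathfrak t$ we have $h_{(1)}\omega'=h$ and $h_{(2)}\omega'=0$. Hence
$$h_{(1)}L_1\omega'=L_1h_{(1)}\omega'+h_{(2)}\omega'=L_1h=0.$$
The form on $\mathfrak t$ is nondegenerate, so $L_1\omega'=0$. By [FZ, Theorem 5.1], $\omega-\omega'$ then commutes with $U$.

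The commutant of $U$ is finite-dimensional, because $\mathcal W$ is a finite sum of simple $U$-modules. It is stable under $L_{-1}$, which is injective in positive weight. So it contains no nonzero vector of weight $2$, and $\omega=\omega'$. ∎

**Remark.** The remaining case $n=0$ follows directly from Theorem D, Lemma 5 and (Q4). There the exceptional algebra is isomorphic to $\mathcal W_s(s,q)$.
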